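\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\mathbb{Q}}}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scK}{\mathcal{K}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scT}{\mathcal{T}}
\newcommand{\scV}{\mathcal{V}}
\newcommand{\Ct}{\widetilde{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
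\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\thick}{thick}

\title{Phantoms on toric varieties and crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which exceptional collections occur on toric varieties.
A dg category with a full exceptional collection
embeds into the derived category of a smooth projective toric variety
if and only if it is defined over the algebraic numbers,
and the variety can always be taken to be
a power of the Hirzebruch surface $\bF_1$.
It follows that there are toric Fano manifolds and flag manifolds
whose derived categories contain phantoms.
As an application,
we find a toric crepant resolution
with a vector bundle which has no higher self-extensions
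and whose summands give a basis of the Grothendieck group,
but which is not a tilting bundle.
\end{abstract}

\section{Introduction}

This paper is concerned with
\begin{itemize}
 \item
tilting bundles,
 \item
exceptional collections, and
 \item
phantom categories
\end{itemize}
on smooth toric varieties of arbitrary dimension.

Let $\scE = \bigoplus_v \scE_v$ be a finite direct sum
of vector bundles on a smooth variety $X$.
One can ask for the following properties:
\begin{itemize}
 \item[(\textbf{A})]
$\scE$ is \emph{acyclic}, that is, $\Ext^i(\scE, \scE) = 0$ for $i \ne 0$.
 \item[(\textbf{K})]
The classes $[\scE_v]$ form a basis of the Grothendieck group $K_0(X)$.
 \item[(\textbf{G})]
$\scE$ is a \emph{generator}, that is,
$\RHom(\scE, G) \ne 0$ for every non-zero complex $G$.
\end{itemize}
A bundle with the properties (\textbf{A})+(\textbf{G})
is a \emph{tilting bundle}.
Ishii and Ueda \cite{IU1, IU2} showed that
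every projective crepant resolution
of a Gorenstein affine toric 3-fold
is a moduli space attached to a dimer model,
with a tautological bundle which is tilting.
On these 3-folds,
(\textbf{A})+(\textbf{K}) implies (\textbf{G})
by the theory of Iyama and Wemyss \cite{IW},
so that generation can be checked by counting.
It is natural to hope that toric geometry
keeps derived categories under similar control
in higher dimensions.

For projective varieties,
the obstruction to such counting is a \emph{phantom},
a non-zero admissible subcategory
whose Grothendieck group and Hochschild homology vanish.
The first phantoms came from surfaces of general type \cite{BBKS, GO}.
Kuznetsov \cite[Conjecture 1.10]{Kuznetsov} conjectured that
in a category with a full exceptional collection,
every exceptional collection of the same length is full.
Krah \cite{Krah} disproved this
by finding a phantom on the blow-up of $\bP^2$ at ten general points,
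and Efimov \cite{Efimov} showed that
every phantom in a suitably strong sense
embeds into some category with a full exceptional collection.
In the opposite direction,
Pirozhkov \cite{Pirozhkov} proved that
del Pezzo surfaces have no phantoms.
Smooth projective toric varieties have full exceptional collections
by Kawamata \cite{Kawamata},
and we are not aware of any earlier example
of a phantom on one of them.

Let $\bF_1$ be the blow-up of $\bP^2$ at a point.
Its $n$-th power $\bF_1^n$ is a toric Fano manifold.
All triangulated categories below come with dg enhancements.
Our main result says that
the field of definition is the only restriction
on an exceptional collection on a toric variety:

\begin{theorem} \label{th:main}
Let $\scC$ be a $\bC$-linear triangulated category
with finite-dimensional $\Hom^*$-spaces
and a full exceptional collection.
Then the following are equivalent:
\begin{enumerate}
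 \item[\textup{(a)}]
$\scC$ embeds into $D^b \coh X$
for some smooth projective toric variety $X$.
 \item[\textup{(b)}]
$\scC$ embeds into $D^b \coh \bF_1^n$ for all sufficiently large $n$.
 \item[\textup{(c)}]
$\scC$ is defined over $\Qbar$.
\end{enumerate}
If $\scC$ is defined over $\bQ$,
then the embedding in \textup{(b)} can be chosen so that
any full exceptional collection of $\scC$
extends to a full exceptional collection on $\bF_1^n$.
\end{theorem}

Here $\scC$ is \emph{defined over} $k \subset \bC$
if it is the base change of a $k$-linear category
with a full exceptional collection.
The closest earlier result is due to Orlov \cite{Orlov_gluing},
who embedded any category with a full exceptional collection
into the derived category of an iterated projective bundle.
His variety is built out of the given category,
whereas in Theorem \ref{th:main}
only the number $n$ depends on $\scC$.
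The theorem is also in the spirit of Murphy's law
for toric vector bundles \cite{Payne},
with the difference that all the objects involved are rigid.

By applying Theorem \ref{th:main} to the surface of Krah,
one obtains the following:

\begin{corollary} \label{cr:phantom}
For all sufficiently large $n$,
the derived category of $\bF_1^n$ contains a phantom,
and an exceptional collection
of length $4^n = \operatorname{rank} K_0(\bF_1^n)$
which is not full.
The derived category of the manifold $\Fl(\bC^{3n})$
of complete flags also contains a phantom.
\end{corollary}

Since $\bF_1$ is a del Pezzo surface,
this shows in particular that
a product of varieties without phantoms can have a phantom.
Corollary \ref{cr:phantom} in turn shows that
(\textbf{A})+(\textbf{K}) does not imply (\textbf{G})
on toric crepant resolutions of large dimension:

\begin{theorem} \label{th:crepant}
There are a projective toric crepant resolution $X \to \Spec R$
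of a Gorenstein affine toric variety with an isolated singularity
and a vector bundle $\scE = \bigoplus_v \scE_v$ on $X$
which satisfies \textup{(\textbf{A})+(\textbf{K})}
but not \textup{(\textbf{G})}.
The algebra $\End \scE$ is a maximal Cohen--Macaulay $R$-module
and has infinite global dimension.
\end{theorem}

Thus $\End \scE$ is not a non-commutative crepant resolution,
although it is Cohen--Macaulay
and $\scE$ has the expected number of summands.
The variety $X$ in Theorem \ref{th:crepant} does have a tilting bundle.
Our results do not decide
whether every smooth projective toric variety has a tilting bundle,
or whether every Gorenstein affine toric variety
has a non-commutative crepant resolution
\cite[Conjecture 3.7]{VdB}.
We also make no attempt to bound the dimensions of the examples.

The proof of Theorem \ref{th:main} passes through finite posets.
Extensions between simple representations of a poset
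are computed by the cohomology of intervals
\cite{Cibils, Igusa-Zacharia}.
We use a version of this fact for families of simplicial complexes,
and the rational Hurewicz theorem
to show that such families realize every diagram
of rational chain complexes.
A separate algebraic construction
passes from $\bQ$ to $\Qbar$.
For Theorem \ref{th:crepant},
we use the truncation which underlies
the gluing of silting objects and weight structures
\cite{Aihara-Iyama, Bondarko}.
Analogues of Theorem \ref{th:crepant}
for complexes and modules over finite-dimensional algebras
were derived from Krah's example
by Kalck \cite{Kalck} and by Chang and Tang \cite{Chang-Tang}.

The plan of the paper is as follows:
In Section \ref{sc:gluing},
we fix conventions on exceptional collections and gluing.
In Section \ref{sc:posets},
we recall derived categories of posets.
In Section \ref{sc:simplicial},
we realize their objects by families of simplicial complexes.
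In Section \ref{sc:rational},
we embed categories defined over $\bQ$ into those of posets,
and in Section \ref{sc:algebraic}
we do the same over $\Qbar$.
In Section \ref{sc:toric},
we prove Theorem \ref{th:main}.
In Section \ref{sc:phantoms},
we prove Corollary \ref{cr:phantom}.
In Section \ref{sc:crepant},
we prove Theorem \ref{th:crepant}.

\section{Exceptional collections and gluing}
 \label{sc:gluing}

Let $k$ be a subfield of $\bC$.
By a \emph{category} over $k$,
we mean a pretriangulated dg category,
considered up to quasi-equivalence,
such that $\Hom^*(X, Y) = \bigoplus_i \Hom(X, Y[i])$
is finite-dimensional for all objects $X$ and $Y$.
An \emph{embedding} is a quasi-functor
which is fully faithful on homotopy categories.
The base change of $\scC$ to a larger field $K$ is written as $\scC_K$.

An object $E$ is \emph{exceptional}
if $\Hom^*(E, E) = k \cdot \mathrm{id}_E$.
A sequence $(E_1, \dots, E_r)$ of exceptional objects
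is an \emph{exceptional collection}
if $\Hom^*(E_j, E_i) = 0$ for $i < j$.
It is \emph{full}
if the triangulated subcategory $\langle E_1, \dots, E_r \rangle$
which it generates is the whole category.
This subcategory is always admissible \cite{Bondal}.

We say that a subcategory $\scA \subset \scC$ is \emph{complemented}
if it is generated by some of the members
of a full exceptional collection of $\scC$.
One can move these members to the beginning of the collection
by mutating the others,
and then replace them
with any other full exceptional collection of $\scA$.
Hence every full exceptional collection of $\scA$
extends to one of $\scC$,
and a composition of complemented embeddings is complemented.

Let $\Phi : \scB \to \scA$ be a dg functor.
Consider the dg category
which contains $\scB$ and $\scA$ as disjoint full subcategories,
has no other objects, and satisfies
$$
 \hom(Y, X) = \hom_\scA(\Phi(Y), X), \qquad
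 \hom(X, Y) = 0
 \qquad (X \in \scA, \ Y \in \scB).
$$
Its pretriangulated hull $\scB \sqcup_\Phi \scA$
is called the \emph{gluing}
(see \cite{Kuznetsov-Lunts, Orlov_gluing}).
Gluing commutes with base change,
and full exceptional collections of $\scB$ and $\scA$
together form one of $\scB \sqcup_\Phi \scA$.
If $\scB$ is generated by one exceptional object $E$
and $\Phi(E) = A$,
then we write the gluing as
$$
 \scA[A] = \langle E, \scA \rangle
$$
and call it the \emph{one-point extension} of $\scA$ by $A$.

\begin{lemma} \label{lm:recognition}
Let $\scA \subset \scC$ be a full pretriangulated subcategory
and $E \in \scC$ be an exceptional object
with $\Hom^*(\scA, E) = 0$.
Assume that a morphism $u : E \to A$ to an object $A \in \scA$
induces an isomorphism $\Hom^*(A, X) \to \Hom^*(E, X)$
for all $X \in \scA$.
Then $\langle E, \scA \rangle$ is equivalent to $\scA[A]$.
\end{lemma}

\begin{proof}
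Represent $u$ by a closed morphism of degree zero.
Composition with $u$ defines a dg functor
from the dg category with objects $E$ and $X \in \scA$
and morphisms
$\hom(E, E) = k$, $\hom(E, X) = \hom(A, X)$, $\hom(X, E) = 0$
to the full dg subcategory of $\scC$ on the same objects.
It is a quasi-equivalence by assumption.
Now take pretriangulated hulls.
\end{proof}

In particular,
$\scA[A]$ depends only on the isomorphism class of $A$ up to shift.

\begin{lemma} \label{lm:extension}
\begin{enumerate}
 \item[\textup{(i)}]
If $(E_1, \dots, E_r)$ is a full exceptional collection of $\scC$,
then $\scC \cong \scA[A]$
for $\scA = \langle E_2, \dots, E_r \rangle$ and some $A \in \scA$.
 \item[\textup{(ii)}]
An embedding $\scA \subset \scD$ induces
an embedding $\scA[A] \subset \scD[A]$ for any $A \in \scA$,
which is complemented if $\scA \subset \scD$ is.
 \item[\textup{(iii)}]
If $E \in \scB$ is exceptional,
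then $\scA[\Phi(E)]$ embeds into $\scB \sqcup_\Phi \scA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $A$ be the image of $E_1$
under the left adjoint of $\scA \subset \scC$,
and apply Lemma \ref{lm:recognition} to the unit $E_1 \to A$.
The statements (ii) and (iii) follow
from the definition of gluing and the same lemma.
\end{proof}

\section{Posets and their representations}
 \label{sc:posets}

A \emph{representation} of a finite poset $P$
is a covariant functor from $P$
to finite-dimensional $k$-vector spaces,
or equivalently a module over the incidence algebra.
We write $D_k(P)$ for the bounded derived category of representations.
For $p \in P$,
let $S_p$ be the simple representation at $p$,
and $F_p$ be the projective representation
$$
 F_p(q) =
 \begin{cases}
  k & q \ge p, \\
  0 & \text{otherwise}.
 \end{cases}
$$
One has $\RHom(F_p, X) = X(p)$,
and every object of $D_k(P)$ is isomorphic
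to a bounded complex of finite sums of the $F_p$.
The $F_p$, suitably ordered, form a full exceptional collection
without higher extensions.
The $S_p$, listed in any order refining that of $P$,
form another full exceptional collection.

Let $B_n$ be the poset of subsets of $\{ 1, \dots, n \}$.

\begin{lemma} \label{lm:Boolean}
If $P$ is a subposet of $P'$ with the induced order,
then $F_p \mapsto F_p$ defines
a complemented embedding $D_k(P) \subset D_k(P')$.
In particular,
$D_k(P)$ has a complemented embedding into $D_k(B_n)$
for any $n \ge |P|$.
\end{lemma}

\begin{proof}
The endomorphism algebra of $\bigoplus_{p \in P} F_p$
is the same for $P$ and $P'$,
which gives the first statement.
The map $p \mapsto \{ q \in P \mid q \le p \}$
identifies $P$ with a subposet of $B_{|P|} \subset B_n$.
\end{proof}

\section{Families of simplicial complexes}
 \label{sc:simplicial}

In this section and the next,
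the ground field is $\bQ$.
A \emph{simplicial complex} on a finite set $V$
is a set of subsets of $V$
which contains $\emptyset$ and is closed under taking subsets.
A \emph{$P$-family} is a collection $K = (K_p)_{p \in P}$
of simplicial complexes on one finite set
such that $K_p \subset K_q$ for $p \le q$.
The reduced simplicial chain complexes define an object
$$
 \Ct(K) \in D_\bQ(P), \qquad
 \Ct(K)(p) = \Ct_\bullet(K_p; \bQ),
$$
where $d$-dimensional simplices are placed
in cohomological degree $-d$.

We use the rational Hurewicz theorem
in the following form
(see e.g.\ \cite{Klaus-Kreck}):

\begin{theorem}[Cartan and Serre] \label{th:Hurewicz}
If $W$ is an $(m-1)$-connected space with $m \ge 2$,
then the Hurewicz map
$\pi_i(W) \otimes \bQ \to H_i(W; \bQ)$
is an isomorphism for $1 \le i \le 2m-2$.
\end{theorem}

\begin{proposition} \label{pr:realization}
Every object of $D_\bQ(P)$ is isomorphic
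to a shift of $\Ct(K)$ for some $P$-family $K$.
\end{proposition}

\begin{proof}
After a shift,
the object is represented by a complex $A$ of projectives
in degrees between $-(2m-1)$ and $-m$ for some $m \ge 2$.
By refining the filtration by degree,
one obtains subcomplexes
$0 = A_0 \subset A_1 \subset \dots \subset A_r = A$
whose successive quotients have the form $F_p[d]$
with $m \le d \le 2m-1$.
We show by induction on $i$
that $A_i \cong \Ct(K)$ for a $P$-family $K$
all of whose members are non-empty and $(m-1)$-connected.
For $i = 0$,
let every $K_q$ be the same point.

Assume that $A_{i-1} \cong \Ct(K)$ and $A_i / A_{i-1} = F_p[d]$.
Then $A_i$ is the cone of a morphism $F_p[d-1] \to \Ct(K)$,
which is the same thing as a class
$$
 z \in \widetilde{H}_{d-1}(K_p; \bQ).
$$
Since $1 \le d-1 \le 2m-2$,
Theorem \ref{th:Hurewicz} gives
a map $g : S^{d-1} \to K_p$ and an integer $c \ne 0$
with $g_* [S^{d-1}] = c z$.
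By simplicial approximation,
we may assume that $g$ is simplicial
for some triangulation of $S^{d-1}$.
Let $C$ be the simplicial mapping cylinder of $g$
with a cone attached along $S^{d-1}$
(cf.~\cite[Section 2.C]{Hatcher}).
It is a finite simplicial complex containing $K_p$,
and it is homotopy equivalent to $K_p \cup_g D^d$ relative to $K_p$.
Every simplex of $C \setminus K_p$ has a vertex outside $K_p$,
and we take these vertices to be new elements of $V$.
Define a $P$-family $K'$ by
$$
 K'_q =
 \begin{cases}
  K_q \cup C & q \ge p, \\
  K_q & \text{otherwise}.
 \end{cases}
$$
For $q \ge p$,
one has $K_q \cap C = K_p$,
so that $K'_q$ is obtained from $K_q$ up to homotopy
by attaching a $d$-cell.
It is $(m-1)$-connected since $d \ge m$.

One has an exact sequence
$$
 0 \to \Ct(K) \to \Ct(K')
  \to F_p \otimes C_\bullet(C, K_p; \bQ) \to 0
$$
of complexes of representations.
The last term is quasi-isomorphic to $F_p[d]$.
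By evaluating at $p$,
one sees that the connecting morphism $F_p[d-1] \to \Ct(K)$
is $\pm c z$.
Since $c$ is invertible in $\bQ$,
this shows $\Ct(K') \cong \Cone(z) \cong A_i$.
\end{proof}

\section{Categories defined over the rational numbers}
 \label{sc:rational}

Let $K$ be a $P$-family on a finite set $V$,
and $2^V$ be the set of subsets of $V$ ordered by inclusion.
Define a partial order on the disjoint union
$$
 P' = 2^V \sqcup P
$$
by keeping the orders on the two parts
and declaring that $\sigma < p$ if and only if $\sigma \in K_p$,
for $\sigma \in 2^V$ and $p \in P$.
This relation is transitive
because each $K_p$ is closed under taking subsets
and $K_p \subset K_q$ for $p \le q$.
No element of $2^V$ lies above an element of $P$,
so that the embedding $D_\bQ(P) \subset D_\bQ(P')$
in Lemma \ref{lm:Boolean} is extension by zero.

\begin{lemma} \label{lm:Koszul}
The subcategory
$\langle S_\emptyset, D_\bQ(P) \rangle \subset D_\bQ(P')$
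is complemented
and equivalent to $D_\bQ(P)[\Ct(K)]$.
\end{lemma}

\begin{proof}
The subcategory is generated by simple representations,
and hence is complemented.
The object $S_\emptyset$ is exceptional,
and $\Hom^*(F_p, S_\emptyset) = 0$ for $p \in P$.

Consider the Koszul complex
$$
 \scK = \Big(
  \cdots \to \bigoplus_{|\sigma| = 2} F_\sigma
  \to \bigoplus_{|\sigma| = 1} F_\sigma
  \to F_\emptyset \Big)
$$
of representations of $P'$,
where $F_\emptyset$ is in degree zero
and the differential is the simplicial boundary.
Its value at $\tau \in 2^V$ is
the reduced chain complex of the simplex $\tau$ shifted by one.
This is acyclic if $\tau \ne \emptyset$,
and is $\bQ$ in degree zero if $\tau = \emptyset$.
Its value at $p \in P$ is $\Ct_\bullet(K_p; \bQ)[1]$.
The values on $P$ form a subcomplex,
so that one has a distinguished triangle
$$
 \Ct(K)[1] \to \scK \to S_\emptyset \xrightarrow{\ u\ } \Ct(K)[2].
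$$
Any $X \in D_\bQ(P)$ vanishes on $2^V$,
and hence satisfies $\Hom^*(\scK, X) = 0$.
Therefore $u$ satisfies the assumption of Lemma \ref{lm:recognition}.
\end{proof}

\begin{proposition} \label{pr:rational}
Any category $\scC$ over $\bQ$ with a full exceptional collection
has a complemented embedding into $D_\bQ(P)$
for some finite poset $P$.
\end{proposition}

\begin{proof}
We use induction on the length of the collection,
the case of length zero being trivial.
Write $\scC \cong \scA[A]$ as in Lemma \ref{lm:extension}(i),
and choose a complemented embedding $\scA \subset D_\bQ(P)$.
By Proposition \ref{pr:realization},
the object $A$ is a shift of $\Ct(K)$ for a $P$-family $K$.
Lemma \ref{lm:extension}(ii) and Lemma \ref{lm:Koszul}
give complemented embeddings
\[
 \scC \cong \scA[A] \subset D_\bQ(P)[\Ct(K)] \subset D_\bQ(P').
 \qedhere
\]
\end{proof}

\section{Categories defined over the algebraic numbers}
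 \label{sc:algebraic}

Let $L \subset \Qbar$ be a number field,
$\Sigma$ be the set of embeddings $L \to \Qbar$,
and $\alpha \in \Sigma$ be the inclusion.
Fix an integer $N \ge 1$.
Let $\Gamma$ be the $\bQ$-linear category
with objects $0, 1, \dots, N$ and morphisms
$$
 \Gamma(i, j) =
 \begin{cases}
  L & i < j, \\
  \bQ & i = j, \\
  0 & i > j,
 \end{cases}
$$
whose composition is the multiplication of $L$.
We write $D_k(\Gamma)$ for the bounded derived category
of finite-dimensional representations of $\Gamma$ over $k$.
The projective representations $G_i = \Gamma(i, -)$,
suitably ordered, form a full exceptional collection,
and the global dimension is at most $N$.
We use the same symbol for a rational object and its base change.

For $\beta \in \Sigma$,
let $M_\beta$ be the representation over $\Qbar$
which has $\Qbar$ at every object
and on which a morphism $l \in L$ acts by $\beta(l)$.

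\begin{lemma} \label{lm:conjugates}
If $\beta \ne \alpha$,
then $\Ext^j(M_\beta, M_\alpha) = 0$ for $j \ne N$.
\end{lemma}

\begin{proof}
Let $M_\gamma^i \subset M_\gamma$ be the subrepresentation
supported on $\{ i, \dots, N \}$.
The decomposition $L \otimes \Qbar = \bigoplus_{\delta \in \Sigma} \Qbar$
gives exact sequences
\begin{equation} \label{eq:syzygy}
 0 \to \bigoplus_{\delta \ne \gamma} M_\delta^{i+1}
  \to G_i \to M_\gamma^i \to 0
 \qquad (\gamma \in \Sigma, \ 0 \le i < N).
\end{equation}
A morphism $M_\gamma^i \to M_\alpha$
is a sequence $(c_i, \dots, c_N)$ of scalars
such that $c_{j+1} \gamma(l) = \alpha(l) c_j$ for all $l \in L$.
Hence for $i < N$,
the space $\Hom(M_\gamma^i, M_\alpha)$ is $\Qbar$
if $\gamma = \alpha$ and zero otherwise.
This settles the case $j = 0$.

Now let $i + 1 < N$.
By \eqref{eq:syzygy},
the space $\Ext^1(M_\gamma^i, M_\alpha)$ is the cokernel of
$$
 \Qbar = \Hom(G_i, M_\alpha)
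  \to \bigoplus_{\delta \ne \gamma} \Hom(M_\delta^{i+1}, M_\alpha).
$$
The target is zero if $\gamma = \alpha$.
If $\gamma \ne \alpha$,
then the target is one-dimensional,
and the map is non-zero
since the surjection $G_i \to M_\alpha^i$
does not vanish on $M_\alpha^{i+1} \subset G_i$.
Thus $\Ext^1(M_\gamma^i, M_\alpha) = 0$ for all $\gamma$.
For $1 \le j < N$,
repeated use of \eqref{eq:syzygy} expresses
$\Ext^j(M_\beta, M_\alpha)$ as a sum of spaces
$\Ext^1(M_\gamma^{j-1}, M_\alpha)$,
which vanish.
The case $j > N$ follows from the bound on the global dimension.
\end{proof}

The representation $M_\alpha$ need not be exceptional.
The next lemma allows us to correct this
by a one-point extension defined over $\bQ$.

\begin{lemma} \label{lm:approximation}
There are an object $W \in D_\bQ(\Gamma)$
and a morphism $\varphi : W \to M_\alpha$ in $D_\Qbar(\Gamma)$
such that
$
 \varphi^* : \RHom(M_\alpha, M_\alpha) \to \RHom(W, M_\alpha)
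$
is an isomorphism.
\end{lemma}

\begin{proof}
Consider the rational representation
which has $L$ at every object
and on which morphisms act by multiplication.
Its base change is $\bigoplus_\beta M_\beta$.
Let $U = (U^{-N} \to \dots \to U^0)$
be a projective resolution of it over $\bQ$.
Lemma \ref{lm:conjugates} gives
\begin{equation} \label{eq:splitting}
 \RHom(U, M_\alpha)
  \cong \RHom(M_\alpha, M_\alpha) \oplus J[-N],
 \qquad
 J = \bigoplus_{\beta \ne \alpha} \Ext^N(M_\beta, M_\alpha).
\end{equation}
The natural map $\Hom(U^{-N}, M_\alpha) \to J$ is surjective.
Write $U^{-N}$ as a direct sum of copies of the $G_i$ over $\bQ$.
Each of them contributes a one-dimensional space
to $\Hom(U^{-N}, M_\alpha)$.
By selecting some of these summands,
one obtains a rational decomposition $U^{-N} = U' \oplus U''$
such that $\Hom(U'', M_\alpha) \to J$ is bijective.

Let $W \subset U$ be the subcomplex
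obtained by replacing $U^{-N}$ with $U'$,
and $\varphi$ be the composition
$W \to U \to \bigoplus_\beta M_\beta \to M_\alpha$.
In the triangle
$$
 \Hom(U'', M_\alpha)[-N]
  \to \RHom(U, M_\alpha)
  \to \RHom(W, M_\alpha) \to,
$$
the first map becomes an isomorphism
when followed by the projection to $J[-N]$
in \eqref{eq:splitting}.
Hence the second map restricts to an isomorphism
on the summand $\RHom(M_\alpha, M_\alpha)$,
and this restriction is $\varphi^*$.
\end{proof}

\begin{lemma} \label{lm:exceptional}
There are a category $\scB$ over $\bQ$ with a full exceptional collection,
a dg functor $\pi : \scB \to D_\bQ(\Gamma)$,
and an exceptional object $E \in \scB_\Qbar$
such that $\pi(E) \cong M_\alpha$.
\end{lemma}

\begin{proof}
Put $\scB = D_\bQ(\Gamma)[W] = \langle e, D_\bQ(\Gamma) \rangle$,
and let $\pi$ be the functor
which sends $e$ to zero and is the identity on $D_\bQ(\Gamma)$.
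The morphism $\varphi$ defines a morphism $e \to M_\alpha$ in $\scB_\Qbar$.
Its cone $E$ satisfies $\pi(E) \cong M_\alpha$,
and Lemma \ref{lm:approximation} says that $\RHom(E, M_\alpha) = 0$.
Together with $\RHom(M_\alpha, e) = 0$,
this gives
\[
 \RHom(E, E) \cong \RHom(E, e[1]) \cong \RHom(e[1], e[1]) = \Qbar.
 \qedhere
\]
\end{proof}

\begin{proposition} \label{pr:algebraic}
Any category $\scC$ over $\Qbar$ with a full exceptional collection
embeds into $D_\Qbar(P)$ for some finite poset $P$.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:extension} and induction on the length of the collection,
it suffices to treat the case $\scC = D_\Qbar(P)[A]$.
After a shift,
$A$ is the base change of a complex
$$
 Q^0 \otimes L \xrightarrow{\ d^0\ } Q^1 \otimes L
  \xrightarrow{\ d^1\ } \cdots \to Q^N \otimes L
$$
for some number field $L \subset \Qbar$ and some $N \ge 1$.
Here the $Q^i$ are projective representations of $P$ over $\bQ$,
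and $d^i \in \Hom(Q^i, Q^{i+1}) \otimes L$.
Take $\Gamma$ for these $L$ and $N$.

A representation $X$ of $\Gamma$ over $\bQ$
comes with maps $L \otimes X(i) \to X(i+1)$,
through which the $d^i$ define a sequence
$$
 \Psi(X) = \big(
  Q^0 \otimes X(0) \to Q^1 \otimes X(1)
  \to \cdots \to Q^N \otimes X(N) \big).
$$
It is a complex,
since the composition in $\Gamma$ is the multiplication of $L$
and $d^{i+1} d^i = 0$.
The construction is exact in $X$,
and gives a dg functor $\Psi : D_\bQ(\Gamma) \to D_\bQ(P)$
whose base change satisfies $\Psi(M_\alpha) \cong A$.

Take $\scB$, $\pi$ and $E$ as in Lemma \ref{lm:exceptional}.
The gluing $\scD = \scB \sqcup_{\Psi \circ \pi} D_\bQ(P)$
is a category over $\bQ$ with a full exceptional collection,
so that it embeds into some $D_\bQ(P')$
by Proposition \ref{pr:rational}.
Since $\Psi(\pi(E)) \cong A$,
Lemma \ref{lm:extension}(iii) gives
\[
 D_\Qbar(P)[A] \subset \scD_\Qbar \subset D_\Qbar(P').
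 \qedhere
\]
\end{proof}

\section{Exceptional collections on toric varieties}
 \label{sc:toric}

From now on,
varieties are defined over $\bC$ unless stated otherwise.
Let $\ell \subset \bF_1$ be the exceptional curve,
$h$ be the pull-back of the class of a line,
and $f = h - \ell$ be the class of a fiber of the ruling.

\begin{lemma} \label{lm:F1}
$D_\bC(B_n)$ has a complemented embedding into $D^b \coh \bF_1^n$.
\end{lemma}

\begin{proof}
The blow-up formula \cite{Orlov_blowup} gives
the full exceptional collection
$$
 (\scO(-2h), \scO(-h), \scO, \scO_\ell)
$$
on $\bF_1$,
and one has $\RHom(\scO, \scO_\ell) = \bC$.
The exterior products of its members,
ordered lexicographically,
form a full exceptional collection on $\bF_1^n$.
For $I \in B_n$,
let $E_I$ be the product whose $i$-th factor is
$\scO$ for $i \in I$ and $\scO_\ell$ for $i \notin I$.
By the K\"unneth formula,
$\RHom(E_I, E_J)$ is $\bC$ if $J \subset I$ and zero otherwise,
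and the products of the restriction maps $\scO \to \scO_\ell$
give generators which are closed under composition.
Hence $\bigoplus_I E_I$ has no higher self-extensions
and has the same endomorphism algebra as $\bigoplus_I F_I$,
so that the $E_I$ generate a subcategory equivalent to $D_\bC(B_n)$.
\end{proof}

The following rigidity statement is well-known:

\begin{lemma} \label{lm:rigid}
Let $X$ be a smooth projective variety over $\Qbar$.
Then any exceptional object $E$ of $D^b \coh X_\bC$
is the base change of an object of $D^b \coh X$.
\end{lemma}

\begin{proof}
There are an integral affine variety $T$ over $\Qbar$
and a perfect complex $\scF$ on $X \times T$
whose fiber at a $\bC$-valued point
lying over the generic point of $T$ is $E$.
By shrinking $T$,
we may assume that all the fibers $\scF_t$ are exceptional.
For $t \in T(\bC)$,
the direct image of
$R\mathcal{H}om(\scF_t \boxtimes \scO, \scF)$ on $T_\bC$
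is a perfect complex whose derived fiber at $t$ is $\bC$.
It is therefore a line bundle near $t$.
A local generator gives a morphism $\scF_t \boxtimes \scO \to \scF$
which is an isomorphism over $t$,
and hence over a neighborhood of $t$.
Thus the isomorphism class of $\scF_t$ is locally constant.
The variety $T_\bC$ is connected
and has a point defined over $\Qbar$,
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The implication (b) $\Rightarrow$ (a) is clear.
Assume (a).
A toric variety is defined over $\Qbar$,
so that the image of a full exceptional collection of $\scC$
descends to $\Qbar$ by Lemma \ref{lm:rigid}.
The category generated by the descended collection
has base change $\scC$, which gives (c).
The implication (c) $\Rightarrow$ (b) follows
from Proposition \ref{pr:algebraic},
Lemma \ref{lm:Boolean} and Lemma \ref{lm:F1}.
If $\scC$ is defined over $\bQ$,
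then one can use Proposition \ref{pr:rational} instead,
and all three embeddings are complemented.
\end{proof}

\section{Phantoms}
 \label{sc:phantoms}

For the blow-up $S$ of $\bP^2$ at ten distinct points,
let $H$ be the pull-back of the class of a line
and $e_1, \dots, e_{10}$ be the exceptional curves.
Put
$$
 D_i = -6 H + 2 \sum_{j=1}^{10} e_j - e_i,
 \qquad
 F = -19 H + 6 \sum_{j=1}^{10} e_j.
$$

\begin{theorem}[{Krah \cite[Theorem 1.1]{Krah}}] \label{th:Krah}
If the ten points are general, then
\begin{equation} \label{eq:Krah}
 (\scO, \scO(D_1), \dots, \scO(D_{10}), \scO(F), \scO(2F))
\end{equation}
is an exceptional collection on $S$ which is not full.
\end{theorem}

\begin{lemma} \label{lm:Krah_rational}
The conclusion of Theorem \ref{th:Krah} holds
for some ten points of $\bP^2(\bQ)$.
\end{lemma}

\begin{proof}
The configurations for which \eqref{eq:Krah} is exceptional
form a non-empty Zariski open subset $T \subset (\bP^2)^{10}$
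by semicontinuity,
and $T$ contains a rational point.
On the family of surfaces over $T$,
take a perfect complex which generates
the derived category of every fiber,
and project it to the orthogonal of \eqref{eq:Krah}
by successive relative mutations.
The resulting complex restricts to zero on a fiber
if and only if \eqref{eq:Krah} is full on that fiber.
Hence fullness is an open condition on $T$.
It fails at a general point by Theorem \ref{th:Krah},
so that it fails everywhere on $T$.
\end{proof}

\begin{lemma} \label{lm:flag}
$D_\bC(B_n)$ embeds into $D^b \coh \Fl(\bC^{3n})$.
\end{lemma}

\begin{proof}
Let $\rho_j$ be the $\bP^1$-fibration on $\Fl(\bC^{3n})$
which forgets the $j$-dimensional subspace,
and $T_i$ be the relative tangent bundle of $\rho_{3i-2}$
for $i = 1, \dots, n$.
On a fiber of $\rho_{3i-2}$ the line bundle $T_i$ has degree $2$,
and on a fiber of $\rho_{3i-1}$ it has degree $-1$.
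The other $T_{i'}$ have degree zero on both.
For $I \in B_n$, put
$$
 E_I = \Big( \bigotimes_{i \in I} T_i \Big) [-|I|].
$$
If there is an element $i \in J \setminus I$,
then $\RHom(E_I, E_J) = 0$ by pushing forward along $\rho_{3i-1}$.
If $J \subset I$,
then $\bigotimes_{i \in I \setminus J} T_i^{-1}$
is the relative canonical bundle
of a $(\bP^1)^{I \setminus J}$-fibration
over a partial flag manifold,
so that $\RHom(E_I, E_J)$ is $\bC$ in degree zero.
It is spanned by the cup product
of the generators of $H^1(T_i^{-1})$ for $i \in I \setminus J$,
as one sees by restricting to a fiber.
Thus compositions of non-zero morphisms are non-zero.
Choose non-zero morphisms $u_I : E_{\{1, \dots, n\}} \to E_I$,
and define $u_{IJ} : E_I \to E_J$ for $J \subset I$
by $u_{IJ} \circ u_I = u_J$.
The $u_{IJ}$ are closed under composition,
and one concludes as in Lemma \ref{lm:F1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:phantom}]
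Take $S$ as in Lemma \ref{lm:Krah_rational}.
By the blow-up formula,
$D^b \coh S$ is defined over $\bQ$
and has a full exceptional collection of length $13$.
The collection \eqref{eq:Krah} has the same length,
so that its orthogonal is a phantom
by the additivity of the Grothendieck group
and of Hochschild homology.
For large $n$,
Proposition \ref{pr:rational} and Lemma \ref{lm:Boolean} give
a complemented embedding $D^b \coh S \subset D_\bC(B_n)$.
By Lemma \ref{lm:F1} and Lemma \ref{lm:flag},
the phantom is an admissible subcategory
for both $\bF_1^n$ and $\Fl(\bC^{3n})$.
Moreover,
there is a full exceptional collection on $\bF_1^n$
whose first $13$ members generate $D^b \coh S$.
Replacing them with \eqref{eq:Krah}
gives an exceptional collection of length $4^n$
which is not full.
\end{proof}

\section{Acyclic bundles on crepant resolutions}
 \label{sc:crepant}

In this section,
we prove Theorem \ref{th:crepant}.
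We first trade the exceptional collection in Corollary \ref{cr:phantom}
for an acyclic bundle on the product with a projective space,
and then pass to the total space of the canonical bundle.
The smallest triangulated subcategory
which contains an object $U$ and is closed under direct summands
is denoted by $\thick(U)$.

Fix $Y = \bF_1^n$ and an exceptional collection
$(E_1, \dots, E_{4^n})$ on $Y$ which is not full.
For integers $s_1 \ll s_2 \ll \cdots$,
the object $E = \bigoplus_j E_j[s_j]$ satisfies
\begin{equation} \label{eq:presilting}
 \Hom(E, E[i]) = 0, \qquad i > 0.
\end{equation}
Choose $a \ge 0$ such that $E$ is represented
by a complex of vector bundles in degrees $[-a, a]$,
and put
$$
 m = a + \dim Y, \qquad Z = Y \times \bP^{2m}.
$$

The bundle $\scO \oplus \scO(f) \oplus \scO(h) \oplus \scO(h+f)$
generates $D^b \coh \bF_1$ by the projective bundle formula.
Let $\scT$ be its $n$-th exterior tensor power on $Y$.
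The direct image of $\scO(bh + cf)$ under the ruling
vanishes for $b = -1$,
and is $\operatorname{Sym}^b(\scO \oplus \scO(1))(c)$ for $b \ge 0$.
Hence $\scO(bh + cf)$ has no higher cohomology for $b, c \ge -1$.
Since the anticanonical class of $\bF_1$ is $2h + f$,
one obtains
\begin{equation} \label{eq:T}
 \Ext^i(\scT, \scT \otimes \omega_Y^{-l}) = 0,
 \qquad i > 0, \ l \ge 0.
\end{equation}

On $\bP^{2m}$, put
$$
 \scV_0 = \bigoplus_{0 < |j| \le m} \scO(j), \qquad
 \nabla_0 = \Omega^m[m], \qquad
 \Delta_0 = \nabla_0^\vee.
$$
The truncated Koszul complex gives a morphism $\scO \to \nabla_0$
whose cone is generated by $\scO(-m), \dots, \scO(-1)$.
Its dual is a morphism $\Delta_0 \to \scO$
whose cone is generated by $\scO(1), \dots, \scO(m)$.
By Bott's formula,
\begin{equation} \label{eq:Bott}
 \RHom(\scV_0, \nabla_0) = \RHom(\Delta_0, \scV_0) = 0,
 \qquad
 \RHom(\Delta_0, \nabla_0) \cong \RHom(\scO, \nabla_0) = \bC.
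\end{equation}
Define objects on $Z$ by
$$
 \scV = \scT \boxtimes \scV_0, \qquad
 \Delta = E \boxtimes \Delta_0, \qquad
 \nabla = E \boxtimes \nabla_0.
$$

\begin{lemma} \label{lm:vanishing}
For $U \in \{ \scV, \Delta \}$ and $W \in \{ \scV, \nabla \}$,
one has
$$
 \Hom(U, W \otimes \omega_Z^{-l}[i]) = 0,
 \qquad i > 0, \ l \ge 0.
$$
\end{lemma}

\begin{proof}
The complex $\RHom(U, W \otimes \omega_Z^{-l})$
is the tensor product of a factor from $Y$
and a factor from $\bP^{2m}$.
The case $l = 0$ follows
from \eqref{eq:presilting}, \eqref{eq:T}, \eqref{eq:Bott}
and the acyclicity of $\scV_0$.

Assume $l \ge 1$.
The bundles $\Omega^m$ and $\scV_0 \cong \scV_0^\vee$
are $(m+1)$-regular in the sense of Castelnuovo and Mumford.
The tensor product of any two of them is $(2m+2)$-regular
\cite[Proposition 1.8.9]{Lazarsfeld},
and has no higher cohomology
after twisting by $\scO(l(2m+1))$.
Let $t \in \{ 0, 1, 2 \}$ be the number
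of objects among $U$ and $W$ which differ from $\scV$.
Then the factor from $\bP^{2m}$ is concentrated in degree $-tm$.
The factor from $Y$ lies in degree zero if $t = 0$ by \eqref{eq:T},
and in degrees at most $ta + \dim Y \le tm$ if $t \ge 1$.
\end{proof}

The cones of both morphisms
$\Delta \to E \boxtimes \scO \to \nabla$
lie in $\thick(\scV)$,
so that one has a triangle
$$
 A \to \Delta \to \nabla \to A[1]
$$
with $A \in \thick(\scV)$.
Since $\scV$ is acyclic,
$A$ is represented by a bounded complex
whose terms are direct summands of sums of copies of $\scV$.
Let $A' \subset A$ be the subcomplex of terms of degree at least $1$,
and put $A'' = A / A'$.
Define
$$
 \scF = \Cone(A' \to \Delta).
$$
This definition and the octahedral axiom give triangles
\begin{equation} \label{eq:triangles}
 \Delta \to \scF \to A'[1] \to, \qquad
 A'' \to \scF \to \nabla \to.
\end{equation}

\begin{lemma} \label{lm:bundle}
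$\scF$ is a vector bundle,
and $\scE_Z = \scF \oplus \scV$ satisfies
$$
 \Ext^i(\scE_Z, \scE_Z \otimes \omega_Z^{-l}) = 0,
 \qquad i > 0, \ l \ge 0.
$$
\end{lemma}

\begin{proof}
Since $m \ge a$,
the objects $\Delta$ and $A'[1]$ are complexes of vector bundles
in non-negative degrees,
and $A''$ and $\nabla$ are complexes of vector bundles
in non-positive degrees.
By \eqref{eq:triangles},
the derived fiber of $\scF$ at every point
is concentrated in degree zero,
so that $\scF$ is a vector bundle.

The first triangle shows that
$\scE_Z$ is an iterated extension of $\Delta$
and summands of sums of $\scV[j]$ with $j \le 0$.
The second shows that
it is also an iterated extension of $\nabla$
and summands of sums of $\scV[j]$ with $j \ge 0$.
Use the former description in the first argument of $\Ext$
and the latter in the second,
and apply Lemma \ref{lm:vanishing}.
\end{proof}

\begin{lemma} \label{lm:basis}
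The classes of the pairwise non-isomorphic
indecomposable summands of $\scE_Z$ form a basis of $K_0(Z)$,
and there is a non-zero object $G \in D^b \coh Z$
with $\RHom(\scE_Z, G) = 0$.
\end{lemma}

\begin{proof}
One has $\thick(\scE_Z) = \thick(\scV \oplus (E \boxtimes \scO))$.
This category is generated by an exceptional collection,
consisting of the objects $E_j \boxtimes \scO$
and the line bundle summands of $\scV$.
Its length $(2m+1) 4^n$ is the rank of the free abelian group $K_0(Z)$.
Since $K_0(\thick(\scE_Z))$ is a direct summand of $K_0(Z)$,
the two groups coincide.
As $\scE_Z$ is acyclic,
$\thick(\scE_Z)$ is the category of perfect complexes
over the finite-dimensional algebra $\End \scE_Z$,
whose Grothendieck group is freely generated
by the indecomposable projective modules.
This proves the first statement.

Since the collection $(E_j)_j$ is not full,
there is a non-zero object $G_Y \in D^b \coh Y$
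with $\RHom(E, G_Y) = 0$.
Then $G = G_Y \boxtimes \nabla_0$ receives no morphism
from any shift of $E \boxtimes \scO$,
and none from any shift of $\scV$ by \eqref{eq:Bott}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crepant}]
Let $p : X \to Z$ be the total space of $\omega_Z$
and $\iota : Z \to X$ be the zero section.
Since $Z$ is a toric Fano manifold,
the contraction of the zero section is
a projective toric crepant resolution $X \to \Spec R$
of the Gorenstein affine toric variety
with coordinate ring $R = \bigoplus_{l \ge 0} H^0(\omega_Z^{-l})$,
whose singularity is isolated.
Let the $\scE_v$ be the pull-backs
of the pairwise non-isomorphic indecomposable summands of $\scE_Z$,
and put $\scE = \bigoplus_v \scE_v$.

Since $p_* \scO_X = \bigoplus_{l \ge 0} \omega_Z^{-l}$,
Lemma \ref{lm:bundle} gives (\textbf{A}).
Since $p^* : K_0(Z) \to K_0(X)$ is an isomorphism,
Lemma \ref{lm:basis} gives (\textbf{K}).
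The object $G$ in that lemma satisfies
$$
 \RHom(p^* \scE_Z, \iota_* G) \cong \RHom(\scE_Z, G) = 0,
$$
so that (\textbf{G}) fails.

Put $\Lambda = \End \scE$.
Grothendieck duality, together with (\textbf{A})
and the triviality of $\omega_X$,
gives $\RHom_R(\Lambda, R) \cong \Lambda$.
Hence $\Lambda$ is a maximal Cohen--Macaulay $R$-module.
For the last statement,
we use the indecomposability argument of \cite{BKR}.
Suppose that $\Lambda$ has finite global dimension.
Then for any point $x \in X$,
one has a triangle
$$
 G' \to \scO_x \to G'' \to G'[1],
 \qquad
 G' = \Hom(\scE, \scO_x) \otimes^{\mathbf{L}}_\Lambda \scE,
$$
where $0 \ne G' \in \thick(\scE)$ and $\RHom(\scE, G'') = 0$.
The $\Lambda$-module $\Hom(\scE, \scO_x)$ has finite length,
so that $G'$ and $G''$ are supported
on a fiber of $X \to \Spec R$.
Serre duality gives
$$
 \Hom(G'', G'[1]) \cong \Hom(G', G''[\dim X - 1])^\vee = 0,
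$$
and the triangle splits.
Since $\scO_x$ is indecomposable,
one has $\scO_x \cong G' \in \thick(\scE)$.
It follows that $\RHom(\scO_x, \iota_* G) = 0$ for all $x \in X$,
which contradicts $G \ne 0$.
\end{proof}

\end{document}
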